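# Second order estimates for complex Hessian equations with gradient-dependent right-hand side

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the second order estimate for all admissible solutions of the complex $k$-Hessian equation on a closed Hermitian manifold, for every $k$ and every smooth positive right-hand side depending on $(x,u,du)$. For $2<k<n$ it was known only under additional convexity assumptions. Our scheme resembles that of Lu and Tsai for the real $(n-1)$-curvature equation, with the logarithm of the largest eigenvalue replaced by a count of the scales at which the solution is not flat. The method also gives global curvature estimates for closed star-shaped $p$-convex and $k$-convex hypersurfaces, for all $p$ and $k$.

## 1. Introduction

All data and solutions are smooth, and $n\ge2$. Let $\Gamma_k=\{\lambda\in\mathbb R^n:\sigma_1,\dots,\sigma_k>0\}$.

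### The problem

On a closed Hermitian manifold $(M,\omega)$ of complex dimension $n$, consider
$$\sigma_k\Big(\chi(x,u)+\sqrt{-1}\,(a\wedge\bar\partial u-\bar a\wedge\partial u)+\sqrt{-1}\,\partial\bar\partial u\Big)=\Psi(x,u,du)>0. \tag{1.1}$$
Here $\chi$ is a real $(1,1)$-form and $a$ is a $(1,0)$-form. A solution is *admissible* if the eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ of the form in parentheses lie in $\Gamma_k$. The problem is to bound the second derivatives of admissible solutions in terms of $\|u\|_{C^1}$.

For equations without gradient terms, see Hou–Ma–Wu [HMW], Székelyhidi [Sz] and Jin–Liu–Zhang [JLZ]. For general $\Psi$, the estimate was known in the following cases.

- $\lambda\in\Gamma_n$: Phong–Picard–Zhang [PPZ] on Kähler manifolds, and Dong–Li [DL] on Hermitian manifolds.
- $k=2$: Chu–Huang–Zhu [CHZ].
- $\lambda\in\Gamma_{k+1}$: Dong [D1].
- Semi-convex solutions: Chen–Tu–Xiang [CTX].
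- $\chi>0$ and $\lambda_n>-\delta\lambda_1$ with $\delta$ small: Dong–Zhang [DZ].

Dong and Zhang record the admissible case with $2<k<n$ as an open problem. They note that the real arguments for $k=n-1,n-2$ do not apply to it. We solve this problem.

**Theorem 1.** *Let $1\le k\le n$, and suppose that $\chi(x,t)$ has eigenvalues in $\Gamma_k$ for $x\in M$ and $|t|\le K$. Every admissible solution of (1.1) with $|u|+|du|\le K$ satisfies*
$$|\nabla^2u|\le C(M,\omega,k,\chi,a,\Psi,K).$$

The bound is for the full real Hessian.

### General statements

Let $\Gamma\subset\{\sigma_1>0\}$ be an open convex symmetric cone in $\mathbb R^n$. Let $f$ be a smooth symmetric concave function on $\Gamma$ such that, for some $c_0>0$,
$$f_i(\lambda):=\frac{\partial f}{\partial\lambda_i}\ge\frac{c_0}{1+|\lambda|}\qquad(1\le i\le n). \tag{H}$$
Two examples are:

- $f=\log\sigma_k$ on $\Gamma_k$. Here $f_i\ge f_1\ge c/\lambda_1$ by [LT, Lemma 2.2].
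- $f=\sum_{i_1<\dots<i_p}\log(\lambda_{i_1}+\dots+\lambda_{i_p})$ on the *$p$-convex* cone, where all these sums are positive.

Let $(M,g)$ be closed, and either **(R)** Riemannian of dimension $n$, or **(C)** almost Hermitian of real dimension $2n$, with almost complex structure $J$. For a symmetric 2-tensor $H$, let $\lambda(H)\in\mathbb R^n$ denote its eigenvalues in case (R), and those of the Hermitian form $\frac12(H+H(J\cdot,J\cdot))$ in case (C).

**Theorem 2.** *Let $\chi(x,t,p)$ be a symmetric 2-tensor that is affine in $p\in T_x^*M$. Suppose that some function $\underline u$ satisfies $\lambda(\nabla^2\underline u+\chi(x,t,d\underline u))\in\Gamma$ for all $x\in M$ and $|t|\le K$. If*
$$f(\lambda(H))=\psi(x,u,du),\qquad H=\nabla^2u+\chi(x,u,du),\qquad\lambda(H)\in\Gamma,$$
*and $|u|+|du|\le K$, then $|\nabla^2u|\le C$. The constant depends only on $M,g,J,f,\chi,\psi,\underline u$ and $K$.*

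The tensor $\sqrt{-1}\partial\bar\partial u(\cdot,J\cdot)$ is the Hermitian part of $\nabla^2u$ plus a term linear in $du$. So Theorem 1 is the case $f=\log\sigma_k$, $\psi=\log\Psi$, $\underline u=0$.

**Theorem 3.** *Assume in addition that $\sum f_i\lambda_i$ is bounded on $\Gamma$, as it is in both examples. Let $M\subset\mathbb R^{n+1}$ be a closed star-shaped hypersurface with outer normal $\nu$, such that $|X|\le K$ and $\langle X,\nu\rangle\ge1/K$. Suppose its principal curvatures satisfy $\kappa\in\Gamma$ and $f(\kappa)=\psi(X,\nu)$. Then $|\kappa|\le C(n,f,K,\|\psi\|_{C^2})$.*

For $p$-convex hypersurfaces with $p>1$, this was known for $p\ge n/2$ (Dong [D2]). For $\sigma_k$ with $1<k<n$, it was known for $k=2$ (Guan–Ren–Wang [GRW]), for $k=n-1,n-2$ (Ren–Wang [RW1, RW2]), and recently for $k\ge n/2$ (Yan [Yan]; independently Yang [Yang] for $k>n/2$). Theorem 3 covers the remaining ranges $1<p<n/2$ and $2<k<n/2$. Condition (H) cannot be dropped, since the estimate fails for the quotients $\sigma_k/\sigma_l$ [GRW].

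### Method

Let $L$ be the linearized operator and $E=1+\sum f_i\kappa_i^2$. The concavity inequality of Lu and Tsai [LT] serves to prove
$$L\log\kappa_1\ge-CE \tag{1.2}$$
with no negative gradient term left over. One may then add an arbitrarily large multiple of a bounded function $w$ with $Lw\ge E-C$, and this absorbs the error caused by the gradient dependence of the right-hand side. They control the third order terms by separating two regimes and using a different mechanism in each.

Our scheme is similar, but their algebraic lemma is special to the real operator $\sigma_{n-1}$. We instead prove (1.2) for a nonlocal substitute for $\log\kappa_1$, namely
$$\Phi=\tfrac12\sum_j(a_j-\delta)_+^2 .$$
Here $a_j$ measures how far $u$ rises above its tangent plane at scale $4^{-j}$. The motivation is that a crease of width $1/\kappa_1$ is visible at about $\log\kappa_1$ scales. Our two regimes are the scales below and above $1/E$. The resulting bound on $\Phi$ gives a modulus of continuity for $du$, and a second maximum principle bounds the Hessian.

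The two-point computations draw on Andrews–Langford–McCoy [ALM]. The rotation in Section 3 is in the spirit of Caffarelli's sup-convolutions with variable radius [C]. A different multi-point maximum principle for $\sigma_2$ and $\sigma_n$ appears in [HLT].

The separation into two regimes is the following lemma. Throughout, $\rho_j=4^{-j}$ and $K\ge1$.

**Lemma 4.** *Let $\mathcal I\subset\mathbb N$ be finite, and let $E,\Theta,\epsilon>0$. Suppose that numbers $W_j\ge0$ satisfy*
$$\rho_j^{-1}\le\Theta\sqrt E\,(W_j+\sqrt E)\qquad(j\in\mathcal I).$$
*Then $\sum_{\mathcal I}\rho_j^{-1}\le\epsilon\sum_{\mathcal I}W_j^2+C(\Theta,\epsilon)E$.*

*Proof.* We have $\rho_j^{-1}\le\frac\epsilon2W_j^2+C'E$ with $C'=\Theta+\Theta^2/(2\epsilon)$. If $\rho_j^{-1}\ge2C'E$, then $\rho_j^{-1}\le\epsilon W_j^2$. The remaining $\rho_j^{-1}$ are distinct powers of $4$ below $2C'E$, so their sum is at most $3C'E$. ∎

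## 2. Preliminaries for Theorem 2

Positive constants $c,C$ depend only on the data in Theorem 2. Further dependence is shown by a subscript.

In case (R), put $J=0$. Call a frame *adapted* if it is orthonormal and $J$ has its standard matrix in it. In adapted frames, $F(H)=f(\lambda(H))$ is a smooth concave function on a convex set of symmetric matrices. It is invariant under conjugation by orthogonal matrices commuting with $J$.

Let $\dot F$ be the derivative of $F$ at the solution. This matrix commutes with $J$. Its eigenvalues are the $f_i$ in case (R) and the $f_i/2$ in case (C). For vectors $\xi$ and matrices $X$, write
$$\dot F\cdot X=\operatorname{tr}(\dot FX),\qquad\|\xi\|^2=\xi^T\dot F\xi,\qquad\|X\|^2=\operatorname{tr}(X\dot FX^T).$$
Single bars denote Euclidean norms. Put
$$\mathcal T=1+\operatorname{tr}\dot F,\qquad E=\mathcal T+\|\nabla^2u\|^2 .$$
We use freely that $|\dot F\cdot(X^TY)|\le\|X\|\|Y\|$, $\|X\|\le|X|\sqrt{\mathcal T}$, $\|X^T\xi\|\le\|X\||\xi|$ and $\|J\xi\|\le\|\xi\|$.

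By (H), $\dot F\ge c(1+|\nabla^2u|)^{-1}I$. Hence $E\ge c(1+|\nabla^2u|)$, and
$$\dot F\ge cE^{-1}I. \tag{2.1}$$
Since $\Gamma\subset\{\sigma_1>0\}$, we also have $\Delta u\ge-C$.

Define
$$Lw=\dot F\cdot(\nabla^2w+\chi_p\,dw)-\psi_p\,dw,\qquad v=\underline u-u+\max|\underline u|+K\ge0 .$$
Put $\underline H=\nabla^2\underline u+\chi(x,u,d\underline u)$. For a fixed $\theta>0$, $\lambda(\underline H-\theta g)$ lies in a fixed compact subset of $\Gamma$. Concavity gives $\dot F\cdot(\underline H-\theta g-H)\ge-C$. As $\chi$ is affine in $p$, it follows that
$$Lv\ge\theta\mathcal T-C. \tag{2.2}$$

**Coordinates.** Fix $r_0\le1$ smaller than a quarter of the injectivity radius. Given $x_0$, take normal coordinates centred there and an adapted frame, written as a matrix $e(x)$, with $e(0)=I$. The derivatives of $e$ can be bounded independently of $x_0$. In this frame
$$H=e^T(D^2u)\,e+A(x,u,Du),$$
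where $A(x,t,p)$ is symmetric and affine in $p$. At the origin,
$$Lw=\dot F\cdot D^2w+\zeta\cdot Dw,\qquad\zeta_l=\dot F\cdot A_{p_l}-\psi_{p_l},\qquad|\zeta|\le C\mathcal T .$$

Write $U=D^2u$. For a unit vector $\mathbf n$, put $S_0=\partial_{\mathbf n}e(0)$. Differentiating the equation at the origin gives
$$\dot F\cdot(\partial_{\mathbf n}U+2US_0+\partial_{\mathbf n}A)=\partial_{\mathbf n}\psi, \tag{2.3}$$
where $\partial_{\mathbf n}A$ and $\partial_{\mathbf n}\psi$ are total derivatives. In particular $|L(\partial_lu)|\le C\sqrt{\mathcal TE}$. For a smooth 1-form $\alpha$, this gives $L|du-\alpha|^2\ge2\|U\|^2-C_\alpha\sqrt{\mathcal TE}$. Therefore
$$L|du-\alpha|^2\ge E-C_\alpha\mathcal T,\qquad\big\|d|du-\alpha|^2\big\|\le C_\alpha\sqrt E, \tag{2.4}$$
where $C_\alpha$ depends on $\|\alpha\|_{C^2}$.

## 3. A two-point concavity inequality

For $d(x,y)\le r_0$, let
$$Z(x,y)=u(y)-u(x)-du_x(\exp_x^{-1}y).$$
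Then $|Z|\le2Kd(x,y)$.

**Lemma 5.** *For each $\beta\ge1$ there are a constant $r_\beta\in(0,r_0)$, independent of $u$, and a function $\phi\ge0$ with $\phi+|d\phi|\le C_\beta$, with the following property.*

*Put $\ell(x,y)=e^{\phi(x)}d(x,y)$. Let $P(t)=b_0+b_1t^\gamma$ with $b_0\ge0$, $b_1>0$ and $1\le\gamma\le2$. Suppose that $y\mapsto Z(x_0,y)/P(\ell(x_0,y))$ has a positive local maximum at $y_0$, where $0<r:=d(x_0,y_0)\le r_\beta$. At $(x_0,y_0)$, set*
$$z_0=Z,\qquad\eta=\ell P'(\ell)/P(\ell)\in(0,2],\qquad\mu=\eta z_0/r .$$
*Then there are a smooth map $\tau$ near $x_0$ with $\tau(x_0)=y_0$, and a number $s\ge cE^{-1/2}$, such that*
$$\tilde a(x)=\frac{Z(x,\tau x)}{P(\ell(x,\tau x))}$$
*satisfies the following at $x_0$, where $W=\|d\log\tilde a\|$ and $\hat s=s+r\sqrt E$:*
$$\frac\mu r\,s\le\frac{2z_0}rW+\big(2+C_\beta(\mu+r)\big)\sqrt E, \tag{3.1}$$
$$\frac{L\tilde a}{\tilde a}\ge(\beta\eta-C_0)\mathcal T-C_0\frac\mu r-C_\beta\Big(1+\frac{r^2}{z_0}E+\hat s^2+\hat sW\Big). \tag{3.2}$$
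*The constants do not depend on $P$. Moreover, $c$ and $C_0\ge1$ do not depend on $\beta$.*

*Proof.* We choose $\phi$ in Step 4. Until then, $C_\beta$ and $O_\beta$ may depend on $\sup|d\phi|$, while $C$ and $O$ do not.

Use the coordinates of Section 2, and write $y_0=r\mathbf n$. Then $Z(0,y)=u(y)-u(0)-Du(0)\cdot y$ and $d(0,y)=|y|$. The first order condition at $y_0$ is
$$q:=Du(y_0)-Du(0)=\mu\mathbf n .$$
Note that $\mu\le4K$ and $r\mu\le2z_0$. Put $s=\|\mathbf n\|$. By (2.1), $s\ge cE^{-1/2}$.

**Step 1: the map $\tau$.** Let $\xi$ be the orthogonal projection of $D\phi(0)+S_0^T\mathbf n$ onto $\{\mathbf n,J\mathbf n\}^\perp$. Define
$$B=\xi\mathbf n^T-\mathbf n\xi^T+(J\xi)(J\mathbf n)^T-(J\mathbf n)(J\xi)^T .$$
Then $B$ is skew, commutes with $J$, and satisfies $B^T\mathbf n=-\xi$. Since $\xi,J\xi,\mathbf n,J\mathbf n$ are mutually orthogonal,
$$\|\xi\|^2\le\|B\|^2\le2\|\xi\|^2+2|\xi|^2s^2,\qquad\|B\|\le2\|D\phi\|+C\sqrt{\mathcal T}+C_\beta s. \tag{3.3}$$

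Put $Q=\exp(rB)$, $R=e(y_0)Q$ and $S=S_0+B$, so that $R=I+rS+O_\beta(r^2)$. Define
$$\tau(x)=y_0+Rx,\qquad V(x)=\exp_x^{-1}\tau(x).$$
The difference $\exp_x^{-1}y-(y-x)$ is a quadratic form in $y-x$ with coefficients smooth in $(x,y)$. The affine map $\tau(x)-x$ has coefficients $O_\beta(r)$. Hence, at the origin,
$$V=r\mathbf n,\qquad DV=rS+O_\beta(r^2),\qquad D^2V=O_\beta(r^2). \tag{3.4}$$

**Step 2: the numerator.** Let $z(x)=Z(x,\tau x)=u(\tau x)-u(x)-Du(x)\cdot V(x)$. In this step a prime denotes evaluation at $y_0$, and all other quantities are evaluated at the origin. By (3.4),
$$Dz=q-rU\mathbf n+r\mu S^T\mathbf n+O_\beta(r^2), \tag{3.5}$$
$$\dot F\cdot D^2z=\dot F\cdot\big(R^TU'R-U-r\partial_{\mathbf n}U-2rUS\big)+O_\beta(r^2E).$$

We have $R^TU'R=Q^T(H'-A')Q$ and $U=H-A$. Concavity and invariance of $F$ give
$$\dot F\cdot(Q^TH'Q-H)\ge\psi'-\psi,\qquad\dot F\cdot(HB)=0 .$$
The second identity comes from differentiating $F(e^{-tB}He^{tB})=F(H)$ at $t=0$. Also
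$$\dot F\cdot(Q^TA'Q)=\dot F\cdot(A'+2rA'B)+O_\beta(r^2\mathcal T).$$
Combining these with (2.3), we obtain
$$\dot F\cdot D^2z\ge(\psi'-\psi-r\partial_{\mathbf n}\psi)-\dot F\cdot(A'-A-r\partial_{\mathbf n}A)-2r\dot F\cdot\big((A'-A)B\big)-C_\beta r^2E .$$

By Taylor's formula, and because $A$ is affine in $p$,
$$\begin{aligned}
\psi'-\psi-r\partial_{\mathbf n}\psi&=\psi_tz_0+\psi_p\cdot(q-rU\mathbf n)+O(r^2+\mu^2),\\
A'-A-r\partial_{\mathbf n}A&=A_tz_0+A_p(q-rU\mathbf n)+O(r^2+r\mu).
\end{aligned}$$
Moreover $|A'-A|\le C(r+\mu)$. When we add $\zeta\cdot Dz$, the terms containing $q-rU\mathbf n$ cancel. Thus
$$Lz\ge r\mu\,\zeta\cdot S^T\mathbf n-Cz_0\mathcal T-C\mu^2-Cr\mu\sqrt{\mathcal T}\,\|B\|-C_\beta r^2E. \tag{3.6}$$

**Step 3: the distance.** Let
$$l(x)=\log\ell(x,\tau x)=\phi+\log r+\tfrac12\log g_x(V/r,V/r).$$
By (3.4), $Dl=D\phi+S_0^T\mathbf n-\xi+O_\beta(r)$. By the choice of $\xi$, the main term lies in the span of $\mathbf n$ and $J\mathbf n$. Hence
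$$\|Dl\|\le C_\beta\hat s. \tag{3.7}$$
Differentiating again gives
$$Ll\le L\phi+\zeta\cdot S^T\mathbf n+\|S\|^2-2\|S^T\mathbf n\|^2+(C+C_\beta r)\mathcal T .$$
Since $|S_0|\le C$ and $B^T\mathbf n=-\xi$,
$$\|S\|^2-2\|S^T\mathbf n\|^2\le\big(\|B\|^2-2\|\xi\|^2\big)+C\sqrt{\mathcal T}\,\|B\|+C\mathcal T .$$
By (3.3), the bracket is at most $C_\beta s^2$.

Now subtract $r\mu Ll$ from (3.6). The terms containing $\zeta$ cancel. Using the last inequality in (3.3), $C_\beta s\sqrt{\mathcal T}\le\mathcal T+C_\beta^2s^2$ and $r\mu\le2z_0$, we get
$$Lz-r\mu Ll\ge r\mu\big(-L\phi-C_1\sqrt{\mathcal T}\,\|D\phi\|-C_\beta s^2\big)-Cz_0\mathcal T-C\mu^2-C_\beta r^2E. \tag{3.8}$$
The constant $C_1$ does not depend on $\phi$.

**Step 4: conclusion.** Take $\phi=\max_Me^{bv}-e^{bv}$, where $b=\max\{C_1^2/(2\theta),\,2\beta/\theta\}$. By (2.2),
$$-L\phi-C_1\sqrt{\mathcal T}\,\|D\phi\|=be^{bv}\big(Lv+b\|Dv\|^2-C_1\sqrt{\mathcal T}\,\|Dv\|\big)\ge\beta\mathcal T-C_\beta .$$
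Differentiating $z=\tilde a\,P(e^l)$ twice and using $r\mu=\eta z_0$ gives
$$\frac{L\tilde a}{\tilde a}=\frac{Lz-r\mu Ll}{z_0}-2\eta\,(D\log\tilde a)^T\dot F\,Dl-\gamma\eta\|Dl\|^2 .$$
Now (3.2) follows from (3.7), (3.8) and $\mu^2/z_0\le2\mu/r$.

Finally, compare $Dz=z_0D\log\tilde a+r\mu Dl$ with (3.5). Using (3.7),
$$\mu s\le z_0W+r\sqrt E+C_\beta r\mu s+C_\beta r(\mu+r)\sqrt E .$$
Choose $r_\beta$ so that $C_\beta r_\beta\le\frac12$. This gives (3.1). ∎

## 4. Equicontinuity of the gradient

In this section fix $\beta=17C_0$, so the constants $C_\beta$ depend only on the data. Define
$$P_j(t)=\rho_j+\frac{t^2}{\rho_j},\qquad a_j(x)=\max_{d(x,y)\le r_0}\frac{Z(x,y)}{P_j(\ell(x,y))}.$$
The functions $a_j$ are continuous, and $0\le a_j\le K$. For each fixed smooth $u$, they tend to $0$ uniformly as $j\to\infty$. So the sum below has finitely many nonzero terms.

**Proposition 6.** *For each $\delta\in(0,1)$ there are $j_0$ and $C_\delta$, depending only on $\delta$ and the data, such that*
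$$\Phi:=\tfrac12\sum_{j\ge j_0}(a_j-\delta)_+^2\le C_\delta\quad\text{on }M.$$

*Proof.* By (2.2) and (2.4), for a suitable $C$ the function $w=|du|^2+Cv$ is uniformly bounded and satisfies $Lw\ge E-C$. Let $x_0$ be a maximum point of $\Phi+Nw$, where $N$ will be chosen below. Put
$$\mathcal I=\{j\ge j_0:a_j(x_0)>\delta\}.$$

For $j\in\mathcal I$, choose a point $y_j$ attaining $a_j(x_0)$. Attach the index $j$ to the quantities in Lemma 5, writing $z_j$ for $z_0$. From $\delta P_j(\ell_j)\le z_j\le2Kr_j\le2K\ell_j$ we get
$$\frac\delta{2K}\rho_j\le r_j\le\ell_j\le\frac{2K}\delta\rho_j .$$
So Lemma 5 applies if $j_0$ is large. Moreover, the numbers $r_j/\rho_j$, $z_j/\rho_j$, $\mu_j$ and $\eta_j=2\ell_j^2/(\rho_j^2+\ell_j^2)$ all lie in $[C_\delta^{-1},C_\delta]$.

Inequality (3.1) now gives
$$cE^{-1/2}\le s_j\le\hat s_j\le C_\delta\rho_j(W_j+\sqrt E). \tag{4.1}$$
Inserting this into (3.2),
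$$\frac{L\tilde a_j}{\tilde a_j}\ge(\beta\eta_j-C_0)\mathcal T-C_\delta\big(\rho_j^{-1}+\rho_jE+\rho_jW_j^2\big).$$

Let $\tilde\Phi=\frac12\sum_{\mathcal I}(\tilde a_j-\delta)^2$. Then $\tilde\Phi\le\Phi$ near $x_0$, with equality at $x_0$. At that point put $m_j=a_j(a_j-\delta)\in(0,K^2]$. Then
$$L\tilde\Phi=\sum_{\mathcal I}\Big(m_j\frac{L\tilde a_j}{\tilde a_j}+a_j^2W_j^2\Big).$$
The constants so far do not depend on $j_0$. Taking $j_0$ large, we obtain
$$L\tilde\Phi\ge\mathcal T\sum_{\mathcal I}m_j(\beta\eta_j-C_0)+\frac{\delta^2}2\sum_{\mathcal I}W_j^2-C_\delta\sum_{\mathcal I}\rho_j^{-1}-C_\delta E. \tag{4.2}$$

We claim that the first sum is nonnegative. Suppose $j\in\mathcal I$ and $\ell_j<\rho_{j+1}$. Then
$$P_{j+1}(\ell_j)\le2\rho_{j+1}\le\tfrac12P_j(\ell_j),$$
so $a_{j+1}\ge2a_j$. Thus $j+1\in\mathcal I$ and $m_j\le\frac12m_{j+1}$. Such indices therefore carry at most half of $\sum_{\mathcal I}m_j$. All other indices have $\eta_j\ge2/17$. Hence $\sum m_j\eta_j\ge\frac1{17}\sum m_j$, and the claim follows from $\beta=17C_0$.

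By (4.1), Lemma 4 applies with $\Theta=C_\delta$. Using it in (4.2) with $\epsilon$ small, we arrive at the analogue of (1.2):
$$L\tilde\Phi\ge\sum_{\mathcal I}\rho_j^{-1}-C'_\delta E .$$
The constant $C'_\delta$ does not depend on $N$, so we may take $N=C'_\delta$. Then
$$0\ge L(\tilde\Phi+Nw)\ge\#\mathcal I-CN\quad\text{at }x_0.$$
Hence $\Phi(x_0)\le CNK^2$. Since $w$ is bounded, $\Phi\le C_\delta$ everywhere. ∎

**Corollary 7.** *The form $du$ has a modulus of continuity depending only on the data.*

*Proof.* Fix a small $\delta$. Increasing $j_0$ if necessary, assume $\rho_{j_0}\le\delta$. By Proposition 6, there is an integer $N_\delta$ such that at each point at most $N_\delta$ indices $j\ge j_0$ have $a_j>2\delta$.

Put $j_1=j_0+2N_\delta$, and let $d(x,x')\le\delta\rho_{j_1}$. Some $j\in[j_0,j_1]$ satisfies both $a_j(x)\le2\delta$ and $a_j(x')\le2\delta$. Write $\rho=\rho_j$. In normal coordinates at $x$, put $p=Du(0)$ and $p'=Du(x')$.

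For $|y|=\rho$, both $Z(x,y)$ and $Z(x',y)$ are at most $C\delta\rho$. Also $|u(x')-u(0)|\le K\delta\rho$ and $\exp_{x'}^{-1}y=y+O(\delta\rho)$. Therefore
$$u(y)-u(0)\le\min\{p\cdot y,\ p'\cdot y\}+C\delta\rho .$$
The mean of the right side over $|y|=\rho$ is $-c|p-p'|\rho+C\delta\rho$.

On the other hand, $\Delta u\ge-C$ and $\sqrt{\det g}\,g^{ij}=\delta_{ij}+O(|y|^2)$. By the divergence theorem, the mean of the radial derivative of $u$ over $|y|=t$ is at least $-Ct$. So the mean of the left side is at least $-C\rho^2$. Hence $|p-p'|\le C\delta$. ∎

## 5. Proof of Theorem 2

Let $\epsilon>0$ be a constant to be fixed. By Corollary 7 and mollification, there is a 1-form $\alpha$ with $|du-\alpha|\le\epsilon$ and $\|\alpha\|_{C^2}\le C_\epsilon$. Put $h=|du-\alpha|^2/(2\epsilon^2)$. By (2.4), after enlarging $C_\epsilon$,
$$0\le h\le\tfrac12,\qquad Lh\ge\frac E{2\epsilon^2}-C_\epsilon\mathcal T,\qquad\|dh\|\le C_\epsilon\sqrt E .$$

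Take $\phi$ and $\ell$ from Lemma 5, now with $\beta=C_0+2C_\epsilon$. For $\gamma\in(1,2)$, define
$$a(x)=\max_{d(x,y)\le r_0}\frac{Z(x,y)}{\ell(x,y)^\gamma},\qquad\Lambda=\max_Ma .$$
The quotient extends continuously by $0$ to the diagonal. We bound $\Lambda$ independently of $u$ and $\gamma$. Below, $o(1)$ denotes quantities that tend to $0$ as $\Lambda\to\infty$ with $\epsilon$ fixed, uniformly in $u$ and $\gamma$.

Let $x_0$ maximize $a/\Lambda+h$. Then $a(x_0)\ge\Lambda/2$. Let $y_0$ attain $a(x_0)$. Since $r\le1$ and $\phi\ge0$,
$$\tfrac12\Lambda r^2\le z_0\le2Kr .$$
Thus $r=o(1)$. For large $\Lambda$, Lemma 5 applies with $P(t)=t^\gamma$ and $\eta=\gamma$. By Corollary 7, $z_0/r=o(1)$, and so $\mu=o(1)$. Also $\mu/r\ge z_0/r^2\ge\Lambda/2$.

The function $\tilde a/\Lambda+h$ has a local maximum at $x_0$. Hence $W\le2\|dh\|\le2C_\epsilon\sqrt E$. For large $\Lambda$, (3.1) gives
$$\frac\mu r\,s\le3\sqrt E .$$
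It follows that $\hat s=o(1)\sqrt E$. Since $s\ge cE^{-1/2}$, it also follows that
$$\Lambda/2\le\mu/r\le C_2E,$$
where $C_2$ does not depend on $\epsilon$. In particular $1=o(1)E$. So the last term of (3.2) is $o(1)E$.

Since $1\le\Lambda/\tilde a\le2$ at $x_0$, we conclude that
$$0\ge\frac{L\tilde a}{\tilde a}+\frac\Lambda{\tilde a}Lh\ge(\beta-C_0-2C_\epsilon)\mathcal T+\Big(\frac1{2\epsilon^2}-C_0C_2-o(1)\Big)E .$$
Fix $\epsilon$ by $1/(2\epsilon^2)=C_0C_2+1$. The inequality then fails for large $\Lambda$, so $\Lambda\le C$.

Letting $\gamma\to2$ gives $Z(x,y)\le Cd(x,y)^2$, and hence $\nabla^2u\le Cg$. Together with $\Delta u\ge-C$, this proves Theorem 2, and with it Theorem 1. ∎

## 6. Proof of Theorem 3

Constants now depend on the data of Theorem 3. Let $\Omega$ be the domain bounded by $M$. Let $u=\langle X,\nu\rangle$, let $h$ be the second fundamental form, and let $e_i$ be a principal frame. Set
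$$Lw=\sum f_i\nabla_i\nabla_iw-d_\nu\psi(\nabla w),\qquad\|\xi\|^2=\sum f_i\xi_i^2,$$
$$E=1+\sum f_i\kappa_i^2,\qquad\mathcal T=1+\sum f_i .$$
As before, (H) gives $E\ge c(1+|\kappa|)$ and $f_i\ge c/E$. The Gauss–Weingarten and Codazzi equations, the differentiated equation, and the bound on $\sum f_i\kappa_i$ give
$$LX=O(1),\qquad L\nu=-E\nu+O(1),\qquad Lu=-Eu+O(1),\qquad\|\nabla u\|\le K\sqrt E. \tag{6.1}$$

### Step 1: counting scales

Let $M_j=(1+\rho_j)M$. The function that is homogeneous of degree one and equals $1$ on $M$ has gradient $\nu/u$, so it is $K$-Lipschitz. Hence $\operatorname{dist}(M,M_j)\ge\rho_j/K$. Define
$$b_j(X)=\max_{Y\in M_j}\frac{2\langle X-Y,\nu(X)\rangle}{|X-Y|^2},\qquad a_j=\frac{\rho_jb_j}u\in(0,2K^2].$$
The ball with centre $X-\nu/b_j$ and radius $1/b_j$ is the largest ball in $(1+\rho_j)\Omega$ that has outer normal $\nu$ at $X$. For fixed $M$, the interior ball condition bounds $b_j$ independently of $j$. So $a_j\to0$ uniformly.

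We claim that the conclusion of Proposition 6 holds for these $a_j$.

Suppose $a_j(X)>\delta$, and let $Y$ attain $b=b_j(X)$. Write $X-Y=r\mathbf n$ with $|\mathbf n|=1$, and put $n_i=\langle\mathbf n,e_i\rangle$. Then $br=2\langle\mathbf n,\nu\rangle\le2$. So $r/\rho_j$ and $b\rho_j$ lie in $[C_\delta^{-1},C_\delta]$.

The ball touches $M_j$ from inside at $Y$. The outer normal of $M_j$ there is therefore
$$\nu'=\nu-br\mathbf n=\nu-2\langle\mathbf n,\nu\rangle\mathbf n .$$
The reflected vectors $e_i'=e_i-2n_i\mathbf n$ form an orthonormal basis of $T_YM_j$. For $j$ large in terms of $\delta$, we have $\langle\nu+\nu',X\rangle\ge2/K-r\ge1/K$. Thus
$$\sum n_i^2=\tfrac14|\nu+\nu'|^2\ge c. \tag{6.2}$$

Parametrize $M$ and $M_j$ by normal coordinates $X(x)$ and $Y(x)$ based on $e_i$ and $e_i'$. Put $D=X(x)-Y(x)$, and define $\tilde b$ by
$$\tfrac12\tilde b\,|D|^2=\langle D,\nu\rangle .$$
Then $\tilde b\le b_j$, with equality at $0$. At that point $D_i=2n_i\mathbf n$ and $D_{ii}=-\kappa_i\nu+h'_{ii}\nu'$, where $h'$ is the second fundamental form of $M_j$. Differentiating the defining identity once gives
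$$\tilde b_i=\frac2r(\kappa_i-b)n_i. \tag{6.3}$$
Differentiating it twice gives
$$\begin{aligned}
\frac{r^2}2L\tilde b&=\langle LD,\nu'\rangle+\langle D,L\nu\rangle+\sum f_i\big(2\langle D_i,\nu_i\rangle-b|D_i|^2-2\tilde b_i\langle D,D_i\rangle\big)\\
&=\langle LD,\nu'\rangle+\langle D,L\nu\rangle+4\sum f_i(b-\kappa_i)n_i^2 .
\end{aligned}$$

The matrix $(1+\rho_j)h'$ represents the second fundamental form of $M$ at $Y/(1+\rho_j)$ in an orthonormal basis. By concavity,
$$\sum f_i\big((1+\rho_j)h'_{ii}-\kappa_i\big)\ge-2\sup|\psi| .$$
Hence $\langle LD,\nu'\rangle\ge-C$. By (6.1), $\langle D,L\nu\rangle\ge-\frac12br^2E-C$. Therefore
$$\frac{L\tilde b}{\tilde b}\ge-E-\frac{C_\delta}{\rho_j}\Big(1+\sum_{i:\,\kappa_i>b_j}f_i\kappa_i\Big).$$

Put $\tilde a_j=\rho_j\tilde b/u$ and $W_j=\|\nabla\log\tilde a_j\|$. Define $\mathcal Lw=Lw+\frac2u\sum f_iu_iw_i$. Then (6.1) yields
$$\frac{\mathcal L\tilde a_j}{\tilde a_j}=\frac{L\tilde b}{\tilde b}-\frac{Lu}u\ge-\frac{C_\delta}{\rho_j}\Big(1+\sum_{i:\,\kappa_i>b_j}f_i\kappa_i\Big),\qquad\mathcal L\frac1u=-\frac{Lu}{u^2}\ge\frac EK-C. \tag{6.4}$$
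By (6.3), $\frac2r\big(\sum f_in_i^2\big)^{1/2}\le W_j+C_\delta\sqrt E$. Together with (6.2) and $f_i\ge c/E$, this is the hypothesis of Lemma 4 with $\Theta=C_\delta$.

Now work at a maximum point of $\Phi+N/u$. Define $\mathcal I$ and $\tilde\Phi$ as in Proposition 6. For $j\in\mathcal I$ we have $\rho_j^{-1}\le C_\delta b_j$. Summing a geometric series for each $i$ gives
$$\sum_{j\in\mathcal I}\rho_j^{-1}\sum_{i:\,\kappa_i>b_j}f_i\kappa_i\le C_\delta\sum_if_i\kappa_i^2\le C_\delta E .$$
So (6.4) and Lemma 4 give
$$\mathcal L\tilde\Phi\ge\delta^2\sum_{\mathcal I}W_j^2-C_\delta\sum_{\mathcal I}\rho_j^{-1}-C_\delta E\ge\sum_{\mathcal I}\rho_j^{-1}-C'_\delta E .$$
Take $N=KC'_\delta$. The maximum principle gives $\#\mathcal I\le CN$, and the claim follows.

### Step 2: equicontinuity of the normal

Let $\delta$ be small, and assume $\rho_{j_0}\le\delta^2$. Define $j_1$ as in Corollary 7. Let $X,X'\in M$ satisfy $|X-X'|\le\rho_{j_1}$, and choose $j\in[j_0,j_1]$ with $a_j(X),a_j(X')\le2\delta$. Put
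$$\rho=\rho_j,\qquad t=\rho\delta^{-1/2},\qquad\xi_\pm=\tfrac12\big(\nu(X)\pm\nu(X')\big).$$
For $Y\in M_j$, write $y=Y-X$. When $|y|\le t$, the bounds on $a_j(X)$ and $a_j(X')$ give
$$\langle y,\xi_+\rangle-|\langle y,\xi_-\rangle|\ge-C\rho .$$

On $M_j\cap\{|y|\le t\}$, consider
$$\varphi=\langle y,\xi_+\rangle-t^{-1}\langle y,\xi_-\rangle^2+\delta^{1/4}t^{-1}|y|^2 .$$
Then $\varphi\ge\delta^{1/4}t^{-1}|y|^2-C\rho$, while $\varphi\le C\rho$ at $Y=(1+\rho)X$. A minimum point therefore satisfies $|y|\le C\delta^{1/8}t$, and so it is interior.

At this point the ambient gradient $D\varphi=\xi_++O(\delta^{1/8})$ is a multiple of the outer normal $\nu_*$ of $M_j$. Both vectors have inner product at least $c$ with $X$, so the multiple is positive and bounded below. Since $\xi_-\perp\xi_+$, we get $\langle\xi_-,\nu_*\rangle=O(\delta^{1/8})$. As $M_j$ has positive mean curvature,
$$0\le\Delta_{M_j}\varphi\le\frac2t\big(n\delta^{1/4}-|\xi_-|^2+\langle\xi_-,\nu_*\rangle^2\big).$$
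Hence $|\nu(X)-\nu(X')|\le C\delta^{1/8}$. So $\nu$ has a uniform modulus of continuity with respect to Euclidean distance.

### Step 3: the curvature bound

Let $0<\epsilon\le1/4$. By Step 2 and a partition of unity, there is a vector field $V$ on $\mathbb R^{n+1}$ with $|V-\nu|\le\epsilon$ on $M$ and $\|V\|_{C^2}\le C_\epsilon$. Put $w=\langle V,\nu\rangle-1+2\epsilon\in[\epsilon,3\epsilon]$. By (6.1),
$$Lw\le-(1-\epsilon)E+C_\epsilon(\sqrt{E\mathcal T}+\mathcal T)\le-\tfrac12E+C_\epsilon\mathcal T,\qquad L\tfrac12|X|^2\ge\mathcal T-C .$$

We follow the computation of [LT, Section 4], with $w$ in place of the support function. Work at a maximum point of
$$G=\log\kappa_1-\tfrac12\log w+\tfrac\beta2|X|^2 .$$
We may assume $\kappa_1\ge1$ there. Let $m$ be its multiplicity. Define the smooth function $\hat\kappa\ge\kappa_1$ by
$$\log\hat\kappa-\tfrac12\log w+\tfrac\beta2|X|^2\equiv\max G. \tag{6.5}$$
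By [BCD, Lemma 5], at the contact point
$$\hat\kappa_i=h_{11i},\qquad\hat\kappa_{ii}\ge h_{11ii}+2\sum_{l>m}\frac{h_{1li}^2}{\kappa_1-\kappa_l}.$$
We also have $h_{11ii}=h_{ii11}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2$. Differentiate the equation twice, and use the standard second derivative formula for concave functions of eigenvalues (see [SUW]). This gives
$$\sum f_ih_{ii11}\ge2\sum_{i>m}\frac{f_i-f_1}{\kappa_1-\kappa_i}h_{11i}^2+d_\nu\psi(\nabla\hat\kappa)-C\kappa_1^2 .$$

Put $t_i=h_{11i}/\kappa_1$. Combining these formulas and using $\kappa_1\le CE$, we obtain
$$L\log\hat\kappa\ge\sum_{i>m}\frac{2\kappa_1}{\kappa_1-\kappa_i}f_it_i^2-\sum_if_it_i^2-CE\ge-\sum_{|\kappa_i|\ge\kappa_1}f_it_i^2-CE .$$
By (6.5), $t_i^2\le w_i^2/(2w^2)+2\beta^2K^2$. Also $\sum_{|\kappa_i|\ge\kappa_1}f_i\le E/\kappa_1^2$. Applying $L$ to (6.5), the terms $\|\nabla w\|^2/(2w^2)$ cancel, and we get
$$0\ge\Big(\frac1{12\epsilon}-C-\frac{2\beta^2K^2}{\kappa_1^2}\Big)E+(\beta-C_\epsilon)\mathcal T-C\beta .$$

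Choose $\epsilon$ with $1/(12\epsilon)\ge C+2$, and then take $\beta=C_\epsilon$. Either $\kappa_1^2\le2\beta^2K^2$, or $c\kappa_1\le E\le C\beta$. In both cases $\max G\le C$. So $\kappa_1\le C$ on $M$, and $\sigma_1(\kappa)>0$ gives $|\kappa|\le C$. ∎
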